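\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vx}{\boldsymbol{x}}
\newcommand{\wt}{\operatorname{weight}}
\newcommand{\Small}{\operatorname{Small}}
\newcommand{\oX}{\mathop{\mathsf{X}}}
\newcommand{\oF}{\mathop{\mathsf{F}}}
\newcommand{\oG}{\mathop{\mathsf{G}}}
\newcommand{\oU}{\mathrel{\mathsf{U}}}

\title{Parameterised Tests and Updates in One-Counter Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{One-counter automata, disequality tests, reachability, Freeze LTL,
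simple programs, parametric timed automata}

\begin{document}

\begin{abstract}
Lechner, Mayr, Ouaknine, Pouly and Worrell showed that flat Freeze LTL can be
model checked on one-counter automata, by deciding reachability in the presence
of parameterised equality and disequality tests. We prove that this reachability
problem and its B\"uchi variant are NP-complete, with all numbers written in
binary. Membership in NP was open even without parameters. The proof gives a
normal form for paths whose size is polynomial in the number of states, edges
and tests, and independent of the constants. If updates may be parameterised as
well, the same normal form shows that both problems are NEXPTIME-complete and
that flat Freeze LTL remains decidable. We then prove that order tests cannot be
added: reachability is undecidable for deterministic automata with one integer
counter, sign tests and parameterised updates. This answers a question of
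Ibarra, Jiang, Tran and Wang from 1993, and implies that reachability is
undecidable for parametric timed automata with two clocks.
\end{abstract}

\maketitle

\section{Introduction}

A computation of a one-counter automaton records a control state and a number at
every step. Freeze LTL extends Linear Temporal Logic with registers, so that a
specification can store one of these numbers and compare it with later ones. For
example,
\[
  \oF\bigl(v\wedge{\downarrow_r}\oX\oG\neg{\uparrow_r}\bigr)
\]
says that the counter, at some visit to state $v$, takes a value that it never
takes again. This formula is \emph{flat}: its binder $\downarrow_r$ needs to be
evaluated at only one position.

Model checking Freeze LTL on one-counter automata is undecidable~\cite{DLS10}.
For flat formulas, Demri and Sangnier~\cite{DS10} replaced registers by
parameters and so reduced model checking to repeated reachability in automata
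that test the counter for equality and disequality with parameters. Lechner,
Mayr, Ouaknine, Pouly and Worrell~\cite{LMOPW18} proved that reachability and
repeated reachability are decidable in this model. They put paths into a normal
form of exponential size and obtained a 2NEXPTIME bound for model checking.
Bollig, Quaas and Sangnier~\cite{BQS19} later showed that model checking is
NEXPTIME-complete.

The complexity of the reachability problem itself has remained open. It is
NP-complete when numbers are written in unary~\cite{BQS19}, which gives only
NEXPTIME for the binary encoding. Even the case without parameters was left open
in~\cite{LMOPW18}, and again by Almagor \emph{et al.}~\cite{ACPSW20}, who gave a
polynomial-time algorithm for coverability. The best upper bounds we know for
that case are due to Chistikov, Leroux, Sinclair-Banks and
Waldburger~\cite{CLSW24}. They are $\mathrm{coNP}^{\mathrm{NP}}$ with disequality
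tests alone, and $\mathrm{P}^{\mathrm{NP}^{\mathrm{NP}}}$ with both kinds of
test. The lower bound is NP~\cite{HKOW09}.

Our first result closes these gaps. Reachability and repeated reachability are
NP-complete, with or without parameterised tests (Theorem~\ref{th:complexity}).
The reason is a normal form for paths of polynomial size (Theorem~\ref{th:nf}).
Since its size does not depend on the numbers in the automaton, it also applies
when updates are parameterised. Both problems are then NEXPTIME-complete. This
extends the result for automata with parameterised updates and no disequality
tests~\cite{HKOW09,LOW15,BCP26}. Flat Freeze LTL stays decidable in this larger
model (Corollary~\ref{cor:mc}).

As pointed out in~\cite{LMOPW18}, all these questions are special cases of a
problem posed by Ibarra, Jiang, Tran and Wang~\cite{IJTW93}: reachability for
\emph{simple programs}, which have one integer counter, sign tests and
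parameterised updates. Our second result is that this problem is undecidable,
even for deterministic programs with a fixed number of parameters
(Theorem~\ref{th:undec}). It follows that reachability is undecidable for
parametric timed automata with two clocks and integer parameters
(Corollary~\ref{cor:undec}). Alur, Henzinger and Vardi~\cite{AHV93} left this
case open between one clock (decidable) and three (undecidable). It is known to
be decidable when there is a single parameter~\cite{BO17,GH21}.

Both proofs build on earlier ideas. The normal form uses the bounded chains
of~\cite{ACPSW20}, and the treatment of decreasing computations and the lifting
of integer computations from~\cite{HKOW09,CLSW24}. Its new ingredient is a way of
descending a chain with a short cycle. The undecidability proof uses the
Arnoux--Rauzy algorithm~\cite{AR91}, in the form of an induction on systems of
interval isometries~\cite{Dyn08,AHS16}. The closest related work is Gambhir's
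recent proof that word equations with length constraints are
undecidable~\cite{Gam26}. He isolates one orbit of a Euclid-like algorithm by
linking several tests through commuting matrices, and then recovers
multiplication from divisibility. Our reduction has the same outline. Its tests
are different, since they must be carried out with one counter, and we link them
by a compactness argument.

\section{Preliminaries}

\subsection{One-Counter Automata with Tests and Parameters}

We use the model of~\cite{LMOPW18}, with parallel edges allowed. A
\emph{one-counter automaton} (1-CA) $\cC=(V,E,\lambda,\tau)$ consists of a finite
directed graph $(V,E)$, a label $\lambda(e)$ for each edge, and a finite set
$\tau(v)\subseteq\N$ for each state. A label is either an update
$\mathrm{add}(a)$ with $a\in\Z$, of \emph{weight} $a$, or an equality test
$\mathrm{eq}(a)$ with $a\in\N$, of weight $0$. The sets $\tau(v)$ are the
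disequality tests. All numbers are written in binary.

The length of a path $\gamma$ is $|\gamma|$, and its weight $\wt(\gamma)$ is the
sum of the weights of its edges. A \emph{cycle} is a nonempty path that ends in
the state where it starts. It is \emph{simple} if there is no other repetition of
states, and \emph{positive} or \emph{negative} according to its weight. We write
$\omega^\infty$ for the infinite repetition of a cycle $\omega$.

A \emph{configuration} is a pair $(v,c)\in V\times\Z$. It is \emph{forbidden} if
$c\in\tau(v)$, and \emph{valid} if $c\geqslant0$ and it is not forbidden. The
\emph{computation} $\gamma(c)$ is the sequence of configurations obtained by
following $\gamma$ from the counter value $c$. It is \emph{nonnegative} if all
its counter values are. It is \emph{valid} if all its configurations are valid
and each edge labelled $\mathrm{eq}(a)$ is taken with counter value $a$.

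An automaton may also have \emph{parameters}, which range over $\N$. It has
\emph{parameterised tests} if parameters occur in equality tests or in the sets
$\tau(v)$, and \emph{parameterised updates} if it has labels
$\mathrm{add}(\pm x)$ for parameters $x$. The \emph{reachability} problem asks
whether, for some values of the parameters, a valid computation leads from one
given configuration to another. The \emph{generalised repeated control-state
reachability} problem, \emph{repeated reachability} for short, asks instead for a
valid infinite computation from a given configuration that visits each of the
given sets $F_1,\ldots,F_k\subseteq V$ infinitely often, where $k\geqslant1$.

\subsection{Flat Freeze LTL}

Freeze LTL adds two constructs to LTL over the alphabet $V$. The formula
${\downarrow_r}\varphi$ stores the current counter value in register $r$ and then
evaluates $\varphi$. The atom $\uparrow_r$ holds if the counter equals the
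content of $r$. A formula is \emph{flat} if no binder occurs in the left argument
of a positive occurrence of $\oU$, or in the right argument of a negative one.
The \emph{model checking} problem asks whether, for some values of the
parameters, some valid infinite computation from a given configuration satisfies
a given flat sentence.

\begin{prop}[{\cite[Theorem 15]{DS10}}]\label{prop:ds}
Model checking a flat sentence $\varphi$ on $\cC$ reduces, in time
$\mathrm{poly}(|\cC|)\cdot2^{O(|\varphi|)}$, to repeated reachability for a 1-CA
with parameterised tests. This automaton has parameterised updates only if $\cC$
has.
\end{prop}

We recall the construction, to make clear that it is indifferent to the updates
of $\cC$. Put $\varphi$ in negation normal form and give each binder its own
register $r$ and a new parameter $x_r$. By flatness, each binder needs to be
evaluated at no more than one position. So a computation satisfies $\varphi$ if
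and only if, for some values $x_r$, it satisfies the LTL formula obtained by
replacing each ${\downarrow_r}\psi$ with ${\uparrow_r}\wedge\psi$ and reading
$\uparrow_r$ as ``the counter equals $x_r$''. Now take the product of $\cC$ with
a generalised B\"uchi automaton for this formula, and check the atoms by tests.

\subsection{Presburger Arithmetic and Divisibility}

Existential Presburger arithmetic is the existential theory of
$\langle\Z,+,<,0,1\rangle$. Its satisfiability problem is in NP
(see~\cite{Haa18}). If atoms $f\mid g$ are allowed, for linear terms $f$ and $g$,
then satisfiability is in NEXPTIME~\cite{LOW15}.

\section{A Polynomial Normal Form for Paths}\label{sec:nf}

A \emph{folded path} is a path written as a sequence of edges and of symbols
$\underline{\omega^k}$, each standing for $k\geqslant1$ iterations of a cycle
$\omega$ without equality tests. Unlike~\cite{LMOPW18}, we do not require
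$\omega$ to be simple. The \emph{size} of a folded path is the number of edges
written down, so $\underline{\omega^k}$ contributes $|\omega|$. For
configurations $s$ and $t$, let $d(s,t)$ be the least size of a folded path that
yields a valid computation from $s$ to $t$. Clearly $d$ satisfies the triangle
inequality. In this section we show that $d(s,t)$ is polynomially bounded
whenever it is finite.

The argument is organised around the states at which the counter can be pumped
up. Away from these states, computations are easy to fold
(Lemma~\ref{lem:nopump}). At these states, the configurations that cannot be
pumped forever lie on a few arithmetic progressions, called chains
(Lemma~\ref{lem:chains}). Moving up a chain is cheap. So is moving down, once one
short cycle does so (Lemma~\ref{lem:cells}). The main step is to show that a
computation which keeps descending through the chains must reveal such a cycle,
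or else a way to pump forever (Lemmas~\ref{lem:short} and~\ref{lem:visits}).
Unbounded pumping is dealt with in Lemma~\ref{lem:lift}, and
Theorem~\ref{th:nf} puts the pieces together.

Fix a 1-CA $\cC$ without parameters and an integer $n\geqslant2$ that bounds
$|V|$, $|E|$ and $\sum_v|\tau(v)|$. All constants implied by $O(\cdot)$ are
absolute. Until Theorem~\ref{th:nf} we assume that $\cC$ has no equality tests.
We often use the following count:
\begin{equation}\label{eq:shifts}
  \text{$\gamma(c)$ contains a forbidden configuration for at most
  $(|\gamma|+1)n$ values of $c$.}
\end{equation}

\begin{lem}[Rotations]\label{lem:rot}
Let $g_1,\ldots,g_r$ be integers with sum $a$.
\begin{enumerate}
\item If $a\leqslant0$, some cyclic rotation of the sequence has all partial sums
at most $0$.
\item If $a>0$, some cyclic rotation has all partial sums at most $a$ and last
term at least $a/r$.
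\end{enumerate}
\end{lem}

\begin{proof}
Extend the sequence periodically to $\Z$, and define $S_i$ by $S_0=0$ and
$S_i-S_{i-1}=g_i$. Then $S_{i+r}=S_i+a$. For (1), choose $h\in[0,r-1]$ with $S_h$
maximal. Then $S_i\leqslant S_h$ for all $i\geqslant h$, so the rotation starting
with $g_{h+1}$ will do. For (2), let $M_i=\max_{j\leqslant i}S_j$. As
$M_{i+r}=M_i+a$, there is an $h$ with $M_h-M_{h-1}\geqslant a/r$. It follows that
$S_h=M_h$ and $g_h\geqslant a/r$. Moreover $S_i\leqslant M_{h+r}=S_h+a$ for
$i\leqslant h+r$. Again start with $g_{h+1}$.
\end{proof}

The next lemma is standard. It makes no claim about validity.

\begin{lem}[Reordering]\label{lem:flow}
For every path there is a folded path of size at most $2n^2$ with the same first
and last state that uses each edge the same number of times.
\end{lem}

\begin{proof}
Cut the path at the first occurrence of each state, and delete cycles from each
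of the at most $n$ pieces. What remains has length at most $n^2$ and still visits
all states of the path. The deleted edges form a circulation. By repeatedly
subtracting the largest possible multiple of a simple cycle in its support, write
it as a sum of multiples of at most $n$ simple cycles. Insert each of these at an
occurrence of one of its states.
\end{proof}

Let $V_+$ be the set of states $q$ at which there starts a positive simple cycle
all of whose prefixes have nonnegative weight. For each $q\in V_+$ fix such a
cycle $\gamma_q$, and let $w_q$ be its weight. By Lemma~\ref{lem:rot}(1), applied
to the negated weights, every positive simple cycle meets $V_+$. Hence
\begin{equation}\label{eq:nonpos}
  \text{every cycle that avoids $V_+$ has weight at most $0$.}
\end{equation}

\begin{lem}[Computations that avoid $V_+$]\label{lem:nopump}
If some valid computation from $s$ to $t$ has all its intermediate states outside
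$V_+$, then $d(s,t)=O(n^3)$.
\end{lem}

\begin{proof}
After setting aside the first and last edge, we may assume that all states lie
outside $V_+$. For $v\notin V_+$, let $p(v)$ be the largest weight of a possibly
empty path from $v$ that avoids $V_+$. This is finite by~\eqref{eq:nonpos}. Call
$c+p(v)$ the \emph{level} of $(v,c)$. No edge between states outside $V_+$
increases the level.

There are at most $2n$ numbers of the form $p(v)$ or $b+p(v)$ with $b\in\tau(v)$.
These numbers and the gaps between them partition $\Z$ into at most $4n+1$
intervals. Among configurations with levels in one interval, validity depends
only on the state. The computation splits into at most $4n+1$ pieces, joined by
single edges, each having its levels in one interval. Apply
Lemma~\ref{lem:flow} to each piece. The new piece has the same end configurations
and the same set of states. Its levels lie between those of its ends, so it is
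valid.
\end{proof}

Let $(q,c)$ be a valid configuration with $q\in V_+$. The computation
$\gamma_q^\infty(c)$ is nonnegative. If it is valid, we say that $(q,c)$
\emph{escapes}. Otherwise its first forbidden configuration is the
\emph{barrier} of $(q,c)$. A \emph{chain} is the set of all valid configurations
with a given state and a given barrier, when this set is nonempty
(cf.~\cite{ACPSW20}). There are at most $n$ chains for each state, and at most
$n^2$ in all.

\begin{lem}[Chains]\label{lem:chains}
The counter values in a chain with state $q$ form a finite arithmetic progression
with difference $w_q$. Iterating $\gamma_q$ gives a valid computation from any
member of the chain to any higher member.
\end{lem}

\begin{proof}
Let $(q,c)$ and $(q,c')$ have barrier $(v,b)$, with $c<c'$. The state $v$ is the
start of exactly one edge of $\gamma_q$. Let $u\geqslant0$ be the weight of the
prefix before that edge. Then $b=c+iw_q+u=c'+i'w_q+u$, where $i$ and $i'$ count
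the iterations completed before the barrier is met. So $c'\leqslant b$, and
$\gamma_q^\infty(c)$ reaches $(q,c')$ after $i-i'$ iterations. Since $(q,c')$ is
valid, this happens before the barrier. The configurations $(q,c+jw_q)$ passed on
the way have the same barrier.
\end{proof}

We now fix the constants
\[
  T=n^4+1,\qquad \ell=n^3(T+1),\qquad H=T(\ell+1)n,\qquad L=Hn+n\ell=O(n^{13}).
\]
A configuration $(q,c)$ is \emph{free} if there are paths $\eta$ and $\Gamma$
from $q$ to $q$, of length at most $L$, such that $\Gamma$ is positive and
$(\eta\Gamma^\infty)(c)$ is valid. In particular, escaping configurations are
free. A configuration is \emph{co-free} if it is free in the \emph{reverse} of
$\cC$, which is obtained by reversing all edges and negating their weights. The
following lemma adapts the lifting argument of~\cite{HKOW09,CLSW24}.

\begin{lem}[Lifting]\label{lem:lift}
If $s$ is free, $t$ is co-free, and some computation leads from $s$ to $t$, then
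$d(s,t)=O(L)$.
\end{lem}

\begin{proof}
Let $\eta$ and $\Gamma$ witness that $s$ is free, with $\wt(\Gamma)=A$. As $t$ is
co-free, there are closed paths $\eta'$ and $\Gamma'$ of length at most $L$, with
$\wt(\Gamma')=-A'<0$, such that for every $k$ the computation along
$\Gamma'^{\,k}\eta'$ that ends in $t$ is valid. Let $\gamma$ be the result of
applying Lemma~\ref{lem:flow} to the given computation, and put
$u=\wt(\eta)+\wt(\eta')$. For large $k$ consider
\[
  \eta\,\Gamma^{A'k}\;\cdot\;\eta^{AA'-1}\,\gamma\,\eta'^{\,AA'-1}\;\cdot\;
  \Gamma'^{\,A(k+u)}\,\eta' .
\]
This path has the same weight as $\gamma$, so it leads from $s$ to $t$. Its first
and last parts are valid. Its middle part does not depend on $k$ and starts from
a value that tends to infinity with $k$, so it too is valid for large $k$. The
folded size is at most $6L+2n^2$.
\end{proof}

A member $(q,c)$ of a chain is \emph{descending} if there is a cycle $\delta$ of
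length at most $L$ such that $\delta(c)$ is nonnegative and ends in a lower
member of the same chain. We do not require $\delta(c)$ to be valid. A member of
a chain is \emph{special} if it is descending or is one of the $H$ highest
members.

\begin{lem}[Cells]\label{lem:cells}
The special configurations can be covered by $O(n^{16})$ sets, called cells, such
that $d(s,t)\leqslant L+n$ whenever $s$ and $t$ lie in the same cell.
\end{lem}

\begin{proof}
Consider one chain, with state $q$. Each of its $H$ highest members forms a cell
by itself. If the chain has descending members, let $(q,c_0)$ be the lowest, with
cycle $\delta$. For every member $(q,c)$ with $c\geqslant c_0$, the computation
$\delta(c)$ is nonnegative, and it ends in a lower member by
Lemma~\ref{lem:chains}. By~\eqref{eq:shifts} it is valid for all but at most
$(L+1)n$ of these members. Each exception forms a cell by itself. The remaining
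members with $c\geqslant c_0$ fall into at most $(L+1)n+1$ stretches of
consecutive members, and these are the other cells.

To go from $(q,c)$ to $(q,c')$ within a stretch, iterate $\delta$ for as long as
the counter exceeds $c'$. Each iteration starts in the stretch, so it is valid
and ends in the chain. Then iterate $\gamma_q$ up to $c'$. We have used
$O(n^{14})$ cells for each of at most $n^2$ chains.
\end{proof}

For the next two lemmas, fix a valid finite computation $\pi$ \emph{in which no
configuration is free or special}. Every configuration of $\pi$ with state in
$V_+$ then belongs to a chain and has at least $H$ members of that chain above
it.

We divide $\pi$ into \emph{visits}. The first visit enters at the first
configuration with state in $V_+$. A visit that enters a chain at $(q,z)$ exits
at the last configuration $(q,y)$ of $\pi$ that lies in this chain and has
$y\geqslant z$. The next visit enters at the first configuration after this exit
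whose state is in $V_+$. The path from an exit to the next entry is a
\emph{move}. Its intermediate states lie outside $V_+$. Write $z_i$ and $y_i$ for
the entry and exit values of visit $i$. By construction,
\begin{equation}\label{eq:decr}
  z_j\leqslant y_j<z_i\leqslant y_i
  \quad\text{whenever $i<j$ are visits to the same chain.}
\end{equation}

\begin{lem}[Short negative cycles]\label{lem:short}
For any $n^2+1$ consecutive visits there are a chain $C$, and a cycle $\delta$ at
the state of $C$, of length at most $\ell$ and weight $-a<0$, such that:
\begin{enumerate}
\item $\delta(y+a)$ is nonnegative for the exit value $y$ of one of these visits
to $C$;
\item two of the entry and exit values of these visits to $C$ differ by at least
$a/n^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Two of the visits are to the same chain. Renumber so that they are visits $0$ and
$r$, with $1\leqslant r\leqslant n^2$. Let $\mu_i$ be the move from visit $i-1$
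to visit $i$, so that $\wt(\mu_i)=z_i-y_{i-1}$. By~\eqref{eq:decr}, the cycle
$\mu_1\cdots\mu_r$ has weight
\[
  (z_r-y_0)-\sum_{0<i<r}(y_i-z_i)<0 .
\]

A \emph{variant} of $\mu_i$ is a nonempty path $\nu$ with the same first and last
state, and with intermediate states outside $V_+$, such that
$\wt(\nu)\geqslant\wt(\mu_i)$ and $\nu(y_{i-1})$ is nonnegative. An \emph{inner
cycle} of a path is a factor that is a cycle avoiding $V_+$.
By~\eqref{eq:nonpos}, deleting an inner cycle does not lower any later counter
value. So it turns a variant into a variant. A variant without inner cycles has
length at most $n$.

Put $\bar y_i=y_i$ for $0\leqslant i<r$, and read the indices of $\bar y$ and of
variants modulo $r$. Given variants $\nu_1,\ldots,\nu_r$, define their
\emph{lags} by $g_i=\bar y_i-\bar y_{i-1}-\wt(\nu_i)$. The lags sum to
$-\wt(\nu_1\cdots\nu_r)$. If we follow $\nu_{h+1}\cdots\nu_{h+r}$ from the value
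$\bar y_h+u$, then the counter value after $\nu_i$ is
$\bar y_i+u-(g_{h+1}+\cdots+g_i)$. Therefore, for $u\geqslant0$,
\begin{equation}\label{eq:lags}
  \parbox{0.8\textwidth}{$(\nu_{h+1}\cdots\nu_{h+r})(\bar y_h+u)$ is nonnegative
  if all partial sums of $g_{h+1},\ldots,g_{h+r}$ are at most $u$.}
\end{equation}

Choose variants $\nu_1,\ldots,\nu_r$ of negative total weight and, subject to
this, of least total length. All their inner cycles are then negative. We claim
that each $\nu_i$ has length at most $(T+1)n$.

Suppose that $\nu_j$ is longer. Divide the $Tn$ edges that follow its first edge
into $T$ blocks of $n$ edges. Each block contains an inner cycle; mark one in
each. Keep these first $Tn+1$ edges, and delete inner cycles from the rest of
$\nu_j$ until that rest has at most $n-1$ edges. Delete all inner cycles from the
other $\nu_i$. The new variants have length at most $(T+1)n$ each, and smaller
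total length than before. So their total weight $A_0$ is nonnegative. By
Lemma~\ref{lem:rot}(1) and~\eqref{eq:lags}, some rotation $\eta_0$ of their
concatenation is nonnegative from one of the exit configurations, say $(q,y)$.

Delete the marked cycles from $\eta_0$ one at a time. This gives cycles
$\eta_1,\ldots,\eta_T$ with weights $A_1,\ldots,A_T$. Then delete all remaining
inner cycles, obtaining a cycle $\Gamma$ of length at most $n^3$ and weight $A$.
We have
\[
  0\leqslant A_0<A_1<\cdots<A_T\leqslant A .
\]
All these cycles have length at most $\ell$ and are nonnegative from every value
$c\geqslant y$. By~\eqref{eq:shifts}, at most $H$ values $c\geqslant y$ make one
of $\eta_0(c),\ldots,\eta_{T-1}(c)$ invalid. Hence all of them are valid for some
$c=y+kw_q$ with $0\leqslant k\leqslant H$. The computation $\gamma_q^k(y)$ is
valid as well, because the chain has $H$ members above $(q,y)$.

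The $T$ values $c+A_0,\ldots,c+A_{T-1}$ are at least $y$ and are distinct modulo
$A$. The values from which $\Gamma^\infty$ meets a forbidden configuration lie in
at most $|\Gamma|n<T$ residue classes modulo $A$. So
$(\gamma_q^k\eta_i\Gamma^\infty)(y)$ is valid for some $i$. As
$|\gamma_q^k\eta_i|\leqslant Hn+\ell\leqslant L$, the configuration $(q,y)$ is
free. This contradiction proves the claim.

Let $-a$ be the total weight of $\nu_1,\ldots,\nu_r$. Apply
Lemma~\ref{lem:rot}(2) to their lags. It gives $h\in[1,r]$ such that
$g_h\geqslant a/r$ and all partial sums of $g_{h+1},\ldots,g_{h+r}$ are at most
$a$. Let $\delta=\nu_{h+1}\cdots\nu_{h+r}$, and let $C$ be the chain of visit
$h$. The claim gives $|\delta|\leqslant\ell$, and~\eqref{eq:lags} gives (1) with
$y=\bar y_h$. For (2), note that
$a/n^2\leqslant g_h\leqslant\bar y_h-y_{h-1}-\wt(\mu_h)=\bar y_h-z_h$.
\end{proof}

The cycle just found may be too negative to be iterated within its chain. We now
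show that this cannot happen many times. The counting argument at the end of the
proof is of the kind used in~\cite{ES06} and in a lemma of Goemans
(see~\cite{Rad98}).

\begin{lem}[Number of visits]\label{lem:visits}
The computation $\pi$ has $O(n^8\log n)$ visits. If it leads from $s$ to $t$,
then $d(s,t)=O(n^{12})$.
\end{lem}

\begin{proof}
The second assertion follows from the first. Indeed, each visit can be replaced
by iterations of some $\gamma_q$. Lemma~\ref{lem:nopump} applies to the moves,
and to the parts of $\pi$ before the first and after the last visit.

Group the visits into blocks of $n^2+1$ consecutive visits, ignoring an
incomplete last block. Lemma~\ref{lem:short} assigns a chain to each block. It
suffices to show that a chain $C$, with state $q$, is assigned to $O(n^4\log n)$
blocks. Number these blocks $1,\ldots,B$ in order. Let $\delta_b$, $a_b$ and
$y^{(b)}$ be the cycle and the numbers that the lemma provides for block $b$, and
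put $S_b=a_1+\cdots+a_b$, with $S_0=0$. Let $y$ be the exit value of the first
visit of $\pi$ to $C$. By~\eqref{eq:decr} and Lemma~\ref{lem:short}(2),
\[
  y-y^{(b)}\geqslant S_{b-1}/n^2 .
\]

Suppose that $S_{b-1}\geqslant n^3a_b$ for some $b$. Then
$y-na_b\geqslant y^{(b)}$, so $\delta_b^n(c)$ is nonnegative for every
$c\geqslant y$. Since $(n\ell+1)n\leqslant H$, it is valid for some $c=y+kw_q$
with $0\leqslant k\leqslant H$. None of the $n+1$ configurations $(q,c-ia_b)$,
for $0\leqslant i\leqslant n$, escapes. Otherwise the path
$\gamma_q^k\delta_b^i$, of length at most $L$, would show that $(q,y)$ is free.
So two of them lie in the same chain, and $w_q$ divides $ia_b$ for some
$1\leqslant i\leqslant n$. Now $\delta_b^i(y)$ is nonnegative and ends at a value
in $[y^{(b)},y)$ that is congruent to $y$ modulo $w_q$. This value belongs to
$C$. Thus $(q,y)$ is descending, which is a contradiction.

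Consequently $S_b>(1+n^{-3})S_{b-1}$ for all $b$, and so $S_{b+n^3}>2S_b$. Let
$m=\lfloor B/n^3\rfloor$ and $u_j=S_{jn^3}-S_{(j-1)n^3}$ for
$1\leqslant j\leqslant m$. Then $u_j>u_1+\cdots+u_{j-1}$, so the $2^m$ subset
sums of $u_1,\ldots,u_m$ are distinct. Each of them is, up to sign, the weight of
a multiset of at most $mn^3\ell$ edges. As there are at most $n$ edges, we get
$2^m\leqslant(mn^3\ell+1)^n$. Hence $m=O(n\log n)$ and $B=O(n^4\log n)$.
\end{proof}

\begin{lem}[Computations without free configurations]\label{lem:nofree}
If some valid computation from $s$ to $t$ has no free configuration, then
$d(s,t)=O(n^{29})$.
\end{lem}

\begin{proof}
Follow the computation to its first special configuration and choose a cell
containing it. Use Lemma~\ref{lem:cells} to jump to the last configuration of the
computation in that cell. Take one more step and repeat. No cell is chosen twice,
so there are $O(n^{16})$ jumps, each of size $O(n^{13})$. Apart from single
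edges, they are separated by computations to which Lemma~\ref{lem:visits}
applies.
\end{proof}

We can now allow equality tests again and state the result of this section.

\begin{thm}[Polynomial normal form]\label{th:nf}
Let $\cC$ be a 1-CA with at most $n$ states, $n$ edges and $n$ forbidden
configurations. If there is a valid computation from $s$ to $t$, then there is
one given by a folded path of size $O(n^{30})$.
\end{thm}

\begin{proof}
A shortest valid computation repeats no configuration, so it takes each equality
test at most once, as observed in~\cite{LMOPW18}. It therefore suffices to prove
the bound $O(n^{29})$ for a valid computation $s_0,\ldots,s_N$ in the automaton
with the equality tests removed. Let $i$ be the least index of a free
configuration, or $N+1$ if there is none. Let $j$ be the greatest index of a
co-free configuration, or $-1$ if there is none.

If $i\leqslant j$, apply Lemma~\ref{lem:nofree} to $s_0,\ldots,s_{i-1}$, and
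Lemma~\ref{lem:lift} to $s_i$ and $s_j$. Apply Lemma~\ref{lem:nofree} in the
reverse automaton to $s_N,\ldots,s_{j+1}$. If $j<i$, apply
Lemma~\ref{lem:nofree} to $s_0,\ldots,s_{i-1}$, and in the reverse automaton to
$s_N,\ldots,s_i$. In both cases the nonempty pieces are joined by single edges.
\end{proof}

\section{Reachability with Parameterised Tests and Updates}\label{sec:reach}

In this section we turn the normal form into algorithms. As in~\cite{LMOPW18}, a
\emph{path shape} is a folded path whose exponents are left unspecified, and we
express its feasibility in arithmetic. Divisibility takes care of cycles whose
weight depends on the parameters, as in~\cite{HKOW09}.

\begin{lem}[Encoding path shapes]\label{lem:encode}
Given a 1-CA with parameters $\vx$ and a path shape $\xi$, one can construct in
polynomial time an existential formula $\varphi_\xi(\vx,y,y')$ of Presburger
arithmetic with divisibility. It holds if and only if some choice of exponents
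makes $\xi$ a valid computation from counter value $y$ to counter value $y'$. If
there are no parameterised updates, divisibility is not needed.
\end{lem}

\begin{proof}
Introduce a variable for the counter value at each boundary between symbols of
$\xi$ and at both ends, and require the corresponding configurations to be valid.
A single edge gives a linear constraint. Consider a cycle $\omega$, iterated from
$z$ to $z'$. Its weight $w$ is a linear term in $\vx$, and we take a disjunction
over the sign of $w$. If $w=0$, use the constraints for one traversal of
$\omega$.

If $w\neq0$, require that $w\mid z'-z$ and that $z'-z$ has the same sign as $w$.
Take an edge of $\omega$ that starts in state $v$ and follows a prefix of weight
$u$. The counter values before this edge form a progression with difference $w$
from $z+u$ to $z'-w+u$. Let $f$ be the lower and $g$ the upper of these two ends.
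Require
\[
  f\geqslant0\;\wedge\bigwedge_{b\in\tau(v)}
  \Bigl(b<f\;\vee\;b>g\;\vee\;
  \exists\rho\,\bigl(0<\rho<|w|\wedge w\mid b-f-\rho\bigr)\Bigr).
\]
Without parameterised updates, $w$ is a constant, and divisibility by $w$ is
existentially definable in Presburger arithmetic.
\end{proof}

\begin{lem}[Witnesses of repeated reachability]\label{lem:buchi}
In a 1-CA without parameters, a valid computation from $s$ that visits each of
$F_1,\ldots,F_k$ infinitely often exists if and only if one of the following
holds.
\begin{enumerate}
\item There are configurations $t_i$ with state in $F_i$ and a valid computation
$s\longrightarrow^*t_1\longrightarrow^*\cdots\longrightarrow^*t_k
\longrightarrow^+t_1$.
\item A valid computation leads from $s$ to a configuration $(v,c)$, and there
are cycles $\omega$ and $\kappa$ at $v$ without equality tests, as follows. The
cycle $\kappa$ meets every $F_i$. The cycle $\omega$ is simple and positive, and
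all counter values of $\omega(c)$ are nonnegative and exceed every forbidden
value.
\end{enumerate}
\end{lem}

\begin{proof}
Take such an infinite computation. If some configuration occurs in it infinitely
often, then (1) holds. Otherwise the counter tends to infinity. The edges taken
infinitely often then form a strongly connected graph without equality tests.
This graph meets every $F_i$ and contains a positive simple cycle, which gives
(2).

Conversely, (1) gives an infinite computation at once. In case (2), for large $j$
the cycle $\omega^j\kappa$ is positive and, started from $c$, stays nonnegative
and above all forbidden values. So it can be repeated forever.
\end{proof}

\begin{thm}[Complexity of reachability problems]\label{th:complexity}
Reachability and generalised repeated control-state reachability are NP-complete
for 1-CA with equality and disequality tests, whether or not the tests are
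parameterised. If parameterised updates are also allowed, both problems are
NEXPTIME-complete.
\end{thm}

\begin{proof}
The bound of Theorem~\ref{th:nf} is the same for all values of the parameters. To
decide reachability, guess a path shape of that size between the two given
states, and test the formula of Lemma~\ref{lem:encode} for satisfiability with
$\vx\geqslant0$.

For repeated reachability, guess a case of Lemma~\ref{lem:buchi}. In case (1),
guess $k+1$ shapes that fit together, the last one nonempty, and conjoin their
formulas. In case (2), guess one shape and the cycle $\omega$. The existence of
$\kappa$ is a graph property that can be checked in polynomial time, and the
conditions on $\omega$ and $c$ are linear inequalities.

In every case we obtain an existential formula of polynomial size. Its
satisfiability can be tested in NP if it is free of divisibility, and in NEXPTIME
otherwise.

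Reachability is NP-hard without parameters or disequality tests~\cite{HKOW09}.
With parameterised updates it is NEXPTIME-hard, again without disequality
tests~\cite[Corollary 1.2]{BCP26}. It reduces to repeated reachability by adding
an equality test that leads from the target to a new accepting state with a loop
of weight zero.
\end{proof}

The normal form of~\cite{LMOPW18} is also independent of the weights. It could be
used in the same way to obtain decidability with parameterised updates, but at
the cost of a further exponential. Combining Theorem~\ref{th:complexity} with
Proposition~\ref{prop:ds} gives the following.

\begin{cor}[Model checking flat Freeze LTL]\label{cor:mc}
Model checking flat Freeze LTL on 1-CA with parameterised tests and updates is
decidable, in 2NEXPTIME. Without parameterised updates it can be done in
nondeterministic time $\mathrm{poly}(|\cC|)\cdot2^{O(|\varphi|)}$, and so in NP
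for each fixed sentence.
\end{cor}

\section{Reachability with Sign Tests}\label{sec:undec}

In this section we show that parameterised updates and order tests together make
reachability undecidable. A \emph{simple program} has a finite control,
parameters ranging over $\N$, and one counter that ranges over $\Z$ and is
initially zero. An instruction adds or subtracts $1$ or a parameter, branches on
whether the counter is negative, zero or positive, jumps, or accepts. All our
programs are deterministic, and they may reject by running forever. The
reachability problem asks whether a program accepts for some values of its
parameters.

Call a relation on $\N$ \emph{definable} if it is a projection of the set of
parameter values accepted by such a program. A program can reset its counter by
counting to zero, so definable relations are closed under conjunction. A program
can add any fixed linear term in the parameters to its counter. It can therefore
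check linear equations and inequalities and, by repeated subtraction,
divisibility of one positive linear term by another.

Our aim is to define squaring. What divisibility alone cannot provide is a
superlinear \emph{upper} bound on one parameter in terms of another. We obtain
one from a walk generated by four reflections (Lemma~\ref{lem:renorm}). Several
such walks together bound the value of a cubic norm form
(Lemma~\ref{lem:norm}), and two bounds on this form yield squaring
(Lemma~\ref{lem:square}).

For $m\in\N$ let $f_m$ be the involution of $\N$ given by
\[
  f_m(z)=\begin{cases}2m-z&\text{if }z\leqslant2m,\\ z&\text{otherwise.}\end{cases}
\]
Let $v=(a,b,c)$ be a vector of positive integers and write $|v|=a+b+c$. The four
numbers $a$, $b$, $c$ and $|v|$ are the \emph{centres} of $v$. A \emph{walk}
starts at a centre and applies $f_a,f_b,f_c,f_{|v|}$ in this cyclic order. We say
that $v$ \emph{passes at scale $s$} if each of the four walks at some point has a
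value at most $s$.

A simple program can check this when $a,b,c,s$ are linear terms in its
parameters. Its counter holds either $z$ or $-z$, and its control remembers
which. To apply $f_m$ when the counter holds $z$, subtract $2m$. If the result is
at most $0$, it equals $-f_m(z)$; otherwise add $2m$ back. The case of $-z$ is
symmetric, and the comparison with $s$ is done in the same way.

Let $M$ be the Tribonacci matrix, of determinant $1$, defined by
\[
  M(a,b,c)=(a+b+c,\,a,\,b).
\]
Let $\Delta\subseteq\R^3$ be the open cone of vectors whose entries satisfy the
three strict triangle inequalities. All its vectors are positive. The induction
step in the next proof is a discrete version of the Rauzy induction for the
systems of isometries studied in~\cite{Dyn08,AHS16}.

\begin{lem}[Renormalisation]\label{lem:renorm}
Let $u$ be a positive integer vector, $k\geqslant0$ and $v=M^ku$.
\begin{enumerate}
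\item If $s\geqslant2|u|$, then $v$ passes at scale $s$.
\item If $u\in\Delta$ and $v$ passes at scale $s$, then $s\geqslant|u|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_v$ be the undirected multigraph on $\{0,\ldots,2|v|\}$ that has an
\emph{$m$-edge} $\{z,2m-z\}$ for each of the four centres $m$ and each
$0\leqslant z<m$. Equal centres give parallel edges. Each step of a walk either
stays put or follows an edge. Let $D(v)$ be the least number such that every
centre is connected in $G_v$ to a vertex at most $D(v)$. We show by induction on
$k$ that:
\begin{itemize}
\item[(a)] $D(v)=D(u)$;
\item[(b)] every component of $G_v$ contains a vertex at most $2|u|$;
\item[(c)] the vertices greater than $2|u|$ induce a forest.
\end{itemize}
This is trivial for $k=0$. For $k>0$, write $v=(a,b,c)=Mv'$. Then
$v'=(b,c,a')$, where $a'=a-b-c>0$, and $|v'|=a$. Put $p=|v|=2a-a'$. The graph
$G_{v'}$ has vertex set $[0,2a]$. It has the same $a$-, $b$- and $c$-edges as
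$G_v$, and has $a'$-edges in place of $p$-edges.

A vertex $z>2a$ of $G_v$ lies on just one edge, which joins it to $2p-z<2a$. The
other $p$-edges have both ends in $[2(b+c),2a]$. The map $f_a$ sends these
bijectively to the $a'$-edges, since $(2a-z)+(2a-(2p-z))=2a'$. Also, each
$z\leqslant2a$ is connected to $f_a(z)$ in both graphs. It follows that the
components of $G_v$ are those of $G_{v'}$ with some vertices greater than $2a$
added. This gives (b). It also gives (a), because the only centres that differ
are $p$ and $a'=f_a(p)$.

For (c), suppose that $G_v$ has a cycle whose vertex set $Z$ lies above $2|u|$.
Vertices above $2a$ have degree one, so $Z\subseteq[0,2a]$. Let $z$ be an end of
a $p$-edge of the cycle. As $z\geqslant2(b+c)$, it lies on no $b$-edge or
$c$-edge. So the other edge of the cycle at $z$ is an $a$-edge, and
$f_a(z)\in Z$. Replace each $p$-edge of the cycle by its image under $f_a$. We
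obtain $|Z|$ distinct edges of $G_{v'}$ with both ends in $Z$. These contain a
cycle, contrary to the induction hypothesis.

Now we prove (2). If $u\in\Delta$, then $|u|$ is more than twice each entry of
$u$. So the centre $|u|$ is an isolated vertex of $G_u$, and
$s\geqslant D(v)=D(u)\geqslant|u|$.

To prove (1), suppose that some walk stays above $s$ forever. Let $Z$ be the
component of its starting point in the subgraph induced on the vertices above
$s$. By (c), $Z$ is a tree. Regard its edges as transpositions of $Z$. Along the
walk, $f_m$ acts as the product of the $m$-edges of $Z$. So any four consecutive
steps act as a product of all edges of $Z$, each taken once. Such a product is a
cyclic permutation of $Z$, because each factor merges two cycles~\cite{Den59}.
Thus for each $z\in Z$ and each centre $m$, the walk at some point applies $f_m$
to $z$. By (b), some edge joins $Z$ to a vertex at most $s$. The walk takes this
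edge, which is a contradiction.
\end{proof}

The characteristic polynomial $t^3-t^2-t-1$ of $M$ is irreducible over the
rationals. It has a real root $\beta=1.839\ldots$ and two nonreal roots
$\alpha,\bar\alpha$, with $\beta|\alpha|^2=1$. For each root $\theta$ put
\[
  \sigma_\theta(a,b,c)=a+(\theta-1)b+(\theta^2-\theta-1)c .
\]
Here $\theta^2-\theta-1=1/\theta$, and one checks that
$\sigma_\theta(Mv)=\theta\,\sigma_\theta(v)$. The map
$(\sigma_\beta,\sigma_\alpha)$ is a linear isomorphism from $\R^3$ to
$\R\times\C$. Define
\[
  N(v)=\sigma_\beta(v)\,|\sigma_\alpha(v)|^2 .
\]
Then $N(Mv)=N(v)$. For a nonzero integer vector $v$, the number $N(v)$ is the
norm of a nonzero algebraic integer, and so is a nonzero integer. For a positive
integer vector $v$ we therefore have
\begin{equation}\label{eq:normbounds}
  |v|/2\leqslant\sigma_\beta(v)\leqslant|v|,\qquad
  |\sigma_\alpha(v)|\leqslant2|v|,\qquad 1\leqslant N(v)\leqslant4|v|^3 .
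\end{equation}

Lemma~\ref{lem:renorm}(2) says nothing about a vector whose backward orbit under
$M$ misses $\Delta$. We get round this by testing several images of the vector
under matrices that commute with $M$, as in the linked tests of~\cite{Gam26}.

\begin{lem}[Bounding the norm]\label{lem:norm}
There are a definable relation $\Small(v,s)$, between positive integer vectors
and natural numbers, a positive integer vector $e$, and an integer
$K\geqslant1$, such that:
\begin{enumerate}
\item $\Small(xM^ke,s)$ holds whenever $x\geqslant1$, $k\geqslant0$ and
$s\geqslant Kx$;
\item $\Small(v,s)$ implies $N(v)\leqslant4s^3$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\in\R^3$ with $\sigma_\beta(v)>0$, let
$\zeta(v)=\sigma_\alpha(v)/\sigma_\beta(v)$. This complex number determines $v$
up to a positive factor. The set $\zeta(\Delta)$ is nonempty and open, and
$v\in\Delta$ if and only if $\zeta(v)\in\zeta(\Delta)$.

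Let $P$ range over the integer polynomials of degree at most $2$ with
$P(\beta)>0$. Then
\[
  \zeta(P(M)v)=\frac{P(\alpha)}{P(\beta)}\,\zeta(v).
\]
The ratios $P(\alpha)/P(\beta)$ are dense in $\C$. Indeed, evaluation at
$(\beta,\alpha)$ is an isomorphism from the real polynomials of degree at most
$2$ onto $\R\times\C$, and denominators can be cleared. Put
$\rho=|\alpha|/\beta<1$, and consider the compact annulus
\[
  \Omega=\{z\in\C:4\rho\leqslant|z|\leqslant4\}.
\]
By density, the open sets
$\{z:zP(\alpha)/P(\beta)\in\zeta(\Delta)\}$ cover $\Omega$. Fix a finite
subcover, and let $\cA$ be the corresponding set of integer matrices $P(M)$. Let
$\Small(v,s)$ say that $v$ is positive and that, for every $A\in\cA$, the vector
$Av$ is positive and passes at scale $s$. This relation is definable.

For (1), note that the vectors with $\sigma_\beta>0$ and $\zeta=0$ are the
positive multiples of $(\beta^2,\beta,1)$. So every vector with $\sigma_\beta>0$
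and sufficiently small $|\zeta|$ is positive. Let $e=M^j(1,1,1)$. As
$|\zeta(Ae)|$ tends to $0$ with $j$, we can fix $j$ so that $Ae$ is positive for
all $A\in\cA$. Put $K=2\max_{A\in\cA}|Ae|$. Since $A(xM^ke)=M^k(xAe)$, assertion
(1) follows from Lemma~\ref{lem:renorm}(1).

For (2), suppose that $\Small(v,s)$ holds. By~\eqref{eq:normbounds} we have
$0<|\zeta(v)|\leqslant4$. Applying $M^{-1}$ divides $|\zeta|$ by $\rho$, so
$\zeta(M^{-k}v)\in\Omega$ for some $k\geqslant0$. Hence there is an
$A=P(M)\in\cA$ such that the integer vector $u=AM^{-k}v$ lies in $\Delta$. The
vector $Av=M^ku$ passes at scale $s$, so $|u|\leqslant s$ by
Lemma~\ref{lem:renorm}(2). Finally $N(u)=\det(A)N(v)$, where
$\det(A)=P(\beta)|P(\alpha)|^2$ is a positive integer. Thus
$N(v)\leqslant N(u)\leqslant4s^3$.
\end{proof}

We have not listed the matrices in $\cA$. They are fixed once and for all, so the
reduction below is computable. The next proof applies the same test to $y$ and to
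$y+v$, a device that goes back to Pheidas~\cite{Phe87}. It then pins down a
bounded quotient by congruences, as in~\cite{BCP26,Gam26}.

\begin{lem}[Squaring]\label{lem:square}
The relation $z=x^2$ is definable.
\end{lem}

\begin{proof}
Since $z=x^2$ is equivalent to $z+2x+1=(x+1)^2$, it suffices to treat
$x\geqslant1$. We claim that $z=x^2$ if and only if there are positive integer
vectors $v,y$ and an integer $m\geqslant1$ such that, writing $s=K(x+1)$ and
$t=|v|$,
\begin{gather}
  \Small(y,s),\qquad\Small(y+v,s),\label{eq:sq1}\\
  x+1\mid m,\qquad x+2\mid m,\qquad x+3\mid m,\qquad t>64K^3m,\qquad t>z,
  \label{eq:sq2}\\
  t\;\big|\;|y|,\qquad t+1\;\big|\;|y|+x,\qquad t+x\;\big|\;|y|+z.
  \label{eq:sq3}
\end{gather}
All terms here are linear, so these conditions are definable.

If $z=x^2$, take $m=(x+1)(x+2)(x+3)$, $v=M^ke$ with $k$ large, and $y=xv$. Then
\eqref{eq:sq1} holds by Lemma~\ref{lem:norm}(1), and the other conditions are
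immediate.

Conversely, assume the conditions. From $N(v)\geqslant1$ we get
$|\sigma_\alpha(v)|^2\geqslant1/\sigma_\beta(v)$. For one of the two vectors
$y'\in\{y,\,y+v\}$ we have $|\sigma_\alpha(y')|\geqslant|\sigma_\alpha(v)|/2$,
and for both we have $\sigma_\beta(y')\geqslant\sigma_\beta(y)$. By
Lemma~\ref{lem:norm}(2) and~\eqref{eq:normbounds},
\[
  4s^3\geqslant N(y')\geqslant\frac{\sigma_\beta(y)}{4\sigma_\beta(v)}
  \geqslant\frac{|y|}{8t}.
\]
So the positive integer $j=|y|/t$ is at most $32s^3$. The least common multiple
of three consecutive integers is at least half their product. Hence
\eqref{eq:sq2} gives $m\geqslant(x+1)^3/2$ and $t>32s^3$. In particular $j$, $x$,
$x^2$ and $z$ are all less than $t$. Modulo $t+1$ we have $|y|+x\equiv x-j$, so
$j=x$. Modulo $t+x$ we then have $|y|+z\equiv z-x^2$, so $z=x^2$.
\end{proof}

\begin{thm}[Undecidability for simple programs]\label{th:undec}
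The definable relations are exactly the recursively enumerable ones. Reachability
is undecidable for deterministic simple programs, even with a fixed number of
parameters.
\end{thm}

\begin{proof}
Definable relations are clearly recursively enumerable. Multiplication is
definable by Lemma~\ref{lem:square}, since $2xy=(x+y)^2-x^2-y^2$. So the set of
solutions in $\N$ of any polynomial equation with integer coefficients is
definable. By the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Mat93},
every recursively enumerable relation is a projection of such a set.

Now fix a program that defines a nonrecursive set $S\subseteq\N$ through its
first parameter. Given $k$, prefix it with a test that this parameter equals $k$.
The new program accepts for some parameter values if and only if $k\in S$.
\end{proof}

The version of Freeze LTL in~\cite{BQS19} has propositions labelling the states,
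and atoms ${<}r$, ${=}r$ and ${>}r$ that compare the counter with a register. A
parametric timed automaton~\cite{AHV93} has clocks that advance at the same rate,
can be reset to zero, and can be compared with constants and with parameters
ranging over $\N$.

\begin{cor}[Order tests and two clocks]\label{cor:undec}
The following problems are undecidable:
\begin{enumerate}
\item reachability for 1-CA with parameterised updates that can compare the
counter, by $<$, $=$ and $>$, with one of the parameters;
\item model checking a fixed flat sentence with one register and order
comparisons, on 1-CA with parameterised updates;
\item control-state reachability for parametric timed automata with two clocks,
in discrete or dense time.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Simulate a simple program by representing its counter value $c$ as $B+c$,
where $B$ is a new parameter. Sign tests become comparisons with $B$. An
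accepting run is finite, so the simulated counter stays nonnegative if $B$ is
large enough. After acceptance, count down to zero.

(2) Use the same simulation, with a first step that adds $B$. Guess the outcome
of each sign test and pass through a state labelled $\mathit{neg}$,
$\mathit{zero}$ or $\mathit{pos}$ accordingly. On acceptance, enter a loop
labelled $\mathit{acc}$. The guesses are checked by the flat sentence
\[
  \oX{\downarrow_r}\Bigl(\oF\mathit{acc}\wedge\oG\bigl(
  (\mathit{neg}\rightarrow{<}r)\wedge(\mathit{zero}\rightarrow{=}r)\wedge
  (\mathit{pos}\rightarrow{>}r)\bigr)\Bigr).
\]

(3) A reduction from simple programs is given in~\cite{AHV93}. For completeness,
here is one from (1). Represent a counter value $z$ by a valuation in which one
clock is $0$ and the other is $z$, and let the control remember which is which.
To add $x$, wait until the first clock equals $x$ and reset it. Let $B'$ be a new
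parameter. Waiting until the second clock equals $B'$ and resetting it is
possible exactly when $z\leqslant B'$. It replaces $z$ by $B'-z$ and exchanges
the roles of the clocks. To subtract $x$, do this, add $x$, and do it again.
Tests are guards on the second clock, taken while the first is $0$. Every run of
the timed automaton simulates a valid computation, and every finite valid
computation is simulated once $B'$ is large enough. All delays are fixed by
equalities, so the time domain plays no role.
\end{proof}

\section{Conclusion}

We have determined the complexity of reachability and repeated reachability for
one-counter automata with parameterised equality and disequality tests. Both are
NP-complete when updates are constants and NEXPTIME-complete when updates may be
parameters. Allowing order tests in the second case makes reachability
undecidable. Likewise, on automata with parameterised updates, flat Freeze LTL is
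decidable with equality comparisons and undecidable with order comparisons.

Some quantitative questions remain. We made no attempt to optimise the exponent
in Theorem~\ref{th:nf}. Model checking flat Freeze LTL with parameterised updates
is NEXPTIME-hard~\cite{BQS19} and in 2NEXPTIME, and we do not know its exact
complexity. The product automaton is exponentially large but has only
polynomially many parameters, which may allow a better upper bound. Finally,
reachability for two-clock parametric timed automata is EXPSPACE-complete with
one parameter~\cite{GH21}. It would be interesting to know the least number of
parameters for which it is undecidable.

\end{document}
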